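\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\title[Universality of Anomalous Transport]{Universality of Anomalous Transport in Fibonacci Quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular continuous spectrum and the anomalous transport of the Fibonacci Hamiltonian persist, for every coupling and every phase, under all sufficiently small real perturbations that are exponentially local, including hopping of infinite range. The reason is that the Fibonacci trace map describes any exponentially local Hamiltonian on the Fibonacci chain exactly, near each energy at which a single channel is open. This also yields results without a small parameter, for potentials with tails and for low energies on strips of any width, as well as anomalous transport for bound states of interacting particles.
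\end{abstract}

\maketitle

\section{Introduction}

The Fibonacci Hamiltonian is the operator
\begin{equation}\label{fib}
[H_{\lambda,\omega}\psi](n)=\psi(n+1)+\psi(n-1)+\lambda\omega_n\psi(n)
\end{equation}
in $\ell^2(\Z)$. Here $\lambda>0$, and $\omega$ belongs to the Fibonacci subshift $\Omega\subset\{0,1\}^\Z$, which is the closure of the set of sequences
$$
\omega_n(\theta)=\lfloor\theta+(n+1)\alpha\rfloor-\lfloor\theta+n\alpha\rfloor,\qquad \alpha=\tfrac{\sqrt5-1}{2},\quad \theta\in[0,1).
$$

Given a Hamiltonian $H$ and an initial state $\psi$, the spreading of the wavepacket is recorded by the moments
$$
|X|_\psi^p(t)=\sum_n|n|^p\,|(e^{-itH}\psi)(n)|^2,\qquad
\langle|X|_\psi^p\rangle(T)=\frac2T\int_0^\infty e^{-2t/T}\,|X|_\psi^p(t)\,dt.
$$
Let $\beta^-_\psi(p)$ and $\beta^+_\psi(p)$ be the lower and upper limits of $\log\langle|X|_\psi^p\rangle(T)/\log T$ as $T\to\infty$. We speak of \textit{anomalous transport} if there are $a,b\in(0,1)$ such that
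\begin{equation}\label{anom}
ap\le\beta^-_\psi(p)\le\beta^+_\psi(p)\le bp\qquad\text{for all }p>0.
\end{equation}

Much is known about \eqref{fib}. Its spectrum is a Cantor set of zero measure \cite{S1,S2}, and its spectral measures are singular continuous and of positive dimension for every $\omega$ \cite{DKL}. Damanik and Tcheremchantsev \cite{DT1} turned a scaling estimate for solutions into improved lower bounds on all moments, and they later obtained upper bounds at large coupling \cite{DT2}. Damanik, Gorodetski, and Yessen \cite{DGY} identified $\lim_{p\to\infty}\beta^\pm_{\delta_0}(p)/p$ for every $\lambda$. We refer to \cite{D} for a survey.

All of these results depend on one algebraic fact. The eigenvalue equation is solved by multiplying two $2\times2$ matrices in the order prescribed by $\omega$, so that traces are renormalized by the \textit{trace map} \cite{KKT,OPRSS}
$$
\mathcal T(x,y,z)=(2xy-z,x,y).
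$$
The known extensions retain this feature. They concern potentials that depend on finitely many letters \cite{DL}, tridiagonal operators \cite{Y}, and continuum operators built by concatenating two pieces \cite{DEFGM,DFG}. It is lost once there is any hopping between second neighbors, or the atomic potentials have tails, or the sample has a cross-section whose variables do not separate, or two particles interact. To our knowledge, neither singular continuous spectrum nor anomalous transport has been established for the Fibonacci chain in these situations. It has thus been unclear whether the theory describes a class of quasicrystals or only a solvable model.

We show that it describes a class. Neither nearest-neighbor hopping nor dependence on finitely many letters is needed. What matters is that only one channel is open.

Let $S$ denote the shift, $(Su)(n)=u(n+1)$, both on $\Omega$ and on sequences of vectors. Fix $d\ge1$. We consider families $K=(K_\omega)_{\omega\in\Omega}$ of operators in $\ell^2(\Z;\C^d)$ whose $d\times d$ matrix elements have the form $K_\omega(n,n+j)=k_j(S^n\omega)$. For $\kappa>0$, let $\|K\|_\kappa$ be the least $C$ such that, for all $j$,
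$$
|k_j(\omega)|\le Ce^{-\kappa|j|},\qquad
|k_j(\omega)-k_j(\omega')|\le Ce^{-\kappa(|j|+N)}\ \text{ if $\omega=\omega'$ on $[-N,N]$}.
$$
The families with $\|K\|_\kappa<\infty$ form a Banach space $\cA_\kappa$. A \textit{Hamiltonian} is a real symmetric element $H$ of $\cA_\kappa$. Since $\Omega$ is minimal, the spectrum $\Sigma$ of $H_\omega$ does not depend on $\omega$.

We call $E\in\R$ a \textit{one-channel energy} of $H$ if there is $\sigma_0\in(0,\kappa)$ such that the following hold for every $\omega$:
\begin{itemize}
\item[(C1)] The solutions of $H_\omega u=Eu$ with $|u(n)|=O(e^{\sigma_0|n|})$, which we call \textit{slow}, form a two-dimensional space.
\item[(C2)] Each slow solution $u\ne0$ obeys $\limsup|n|^{-1}\log|u(n)|=0$, both as $n\to+\infty$ and as $n\to-\infty$.
\end{itemize}
Any number of evanescent modes is allowed.

Such an energy carries an invariant. The sequences $\xi^+=\omega(0)$ and $\xi^-=\lim_{\theta\uparrow1}\omega(\theta)$ agree except at the sites $-1,0$, where they read $10$ and $01$, respectively. We will see that each slow solution $u$ for $\xi^-$ determines unique slow solutions $\Gamma_\pm u$ for $\xi^+$ such that $u-\Gamma_\pm u$ decays exponentially at $\pm\infty$. We put
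\begin{equation}\label{inv}
I(E)=\tfrac14\left(\tr(\Gamma_-^{-1}\Gamma_+)-2\right).
\end{equation}
This number measures the scattering caused by the exchange $01\to10$. For \eqref{fib} it equals $\lambda^2/4$.

Our general result is the following.

\begin{theorem}\label{main}
Let $E_0$ be a one-channel energy of a Hamiltonian $H^0\in\cA_\kappa$. There are an open interval $J\ni E_0$ and numbers $\e>0$ and $a,b\in(0,1)$ such that the following hold for every Hamiltonian $H$ with $\|H-H^0\|_\kappa<\e$.
\begin{itemize}
\item[{\rm(a)}] There is a real-analytic curve $\mathbf x:J\to\R^3$ such that $E\in J$ belongs to $\Sigma$ if and only if the forward orbit of $\mathbf x(E)$ under $\mathcal T$ is bounded.
\item[{\rm(b)}] Let $\omega\in\Omega$ and $\psi=f(H_\omega)\phi\ne0$, where $f\in C_c^\infty(J)$ and $\phi$ decays exponentially. Then the spectral measure of $\psi$ is uniformly $a$-H\"older continuous, and $\langle|X|_\psi^p\rangle(T)\gtrsim T^{ap}$ for $p>0$ and large $T$.
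\item[{\rm(c)}] Suppose that the invariant $I(E_0)$ of $H^0$ is not zero. Then $\Sigma\cap J$ has upper box dimension at most $b$, and the states in {\rm(b)} obey $|X|_\psi^p(t)\lesssim(t^b\log t)^p$ for $p>0$ and large $t$.
\end{itemize}
\end{theorem}

The symbols $\lesssim$ and $\gtrsim$ denote inequalities up to a positive constant factor, and $\asymp$ means that both hold. The first application is the stability of the Fibonacci Hamiltonian.

\begin{theorem}\label{stable}
For all $\lambda,\kappa>0$, there are $\e>0$ and $a,b\in(0,1)$ such that the following holds for every Hamiltonian $H$ with $\|H-H_\lambda\|_\kappa<\e$. The spectrum is a Cantor set with
$$
a\le\dim_H\Sigma\le\overline{\dim}_B\,\Sigma\le b.
$$
For every $\omega\in\Omega$, the operator $H_\omega$ has purely singular continuous spectrum, and \eqref{anom} holds for every exponentially decaying $\psi\ne0$.
\end{theorem}

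The next two applications have no small parameter. A function on $\Omega$ is called \textit{H\"older with rate $\kappa$} if its values at $\omega$ and $\omega'$ differ by $O(e^{-\kappa N})$ whenever $\omega=\omega'$ on $[-N,N]$.

\begin{theorem}\label{tails}
Let $v:\Omega\to\R$ be H\"older with some positive rate, and let $[H_\omega\psi](n)=\psi(n+1)+\psi(n-1)+v(S^n\omega)\psi(n)$. Then every $E\in\Sigma$ is a one-channel energy. Consequently, no $H_\omega$ has an eigenvalue, and there is $a>0$ such that $\beta^-_\psi(p)\ge ap$ for all $\omega$, all $p>0$, and all exponentially decaying $\psi\ne0$.
\end{theorem}

This covers every potential $\sum_m\omega_mw(n-m)$ with exponentially decaying $w$.

Now let $\mathsf G$ be a finite connected graph with $d$ vertices, let $v_0,v_1$ be real functions on $\mathsf G$, and consider on the strip $\Z\times\mathsf G$ the operator
\begin{equation}\label{stripop}
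[H_\omega\psi](n,i)=-\psi(n+1,i)-\psi(n-1,i)-\sum_{j\sim i}\psi(n,j)+v_{\omega_n}(i)\psi(n,i).
\end{equation}

\begin{theorem}\label{strip}
For \eqref{stripop}, every energy at which exactly two of the $2d$ Lyapunov exponents vanish is a one-channel energy. This is always the case at $E_0=\min\Sigma$. If $v_1\ge v_0$ and $v_1\not\equiv v_0$, then $I(E_0)\ne0$, so that near $E_0$ the spectrum is purely singular continuous and transport is anomalous.
\end{theorem}

Finally, consider $r\ge2$ particles with a contact interaction of strength $g$,
\begin{equation}\label{many}
\mathbf H_\omega=\sum_{j=1}^r\left(\Delta_j+\lambda g^{1-r}\omega_{x_j}\right)+g\sum_{i<j}\delta_{x_i,x_j}\quad\text{in }\ell^2(\Z^r),
\end{equation}
where $\Delta_j$ is the sum of the two unit shifts in $x_j$. Let $\Pi_\omega$ be the spectral projection onto $\{|E-g\binom r2|<g/2\}$. For large $g$, its range consists of the states in which all particles are bound together. The factor $g^{1-r}$ is the order of the hopping amplitude of such a cluster.

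\begin{theorem}\label{inter}
For every $r\ge2$ and $\lambda>0$, there are $g_0$ and $a,b\in(0,1)$ such that the following holds for $g\ge g_0$ and all $\omega\in\Omega$. On the range of $\Pi_\omega$, the spectrum of $\mathbf H_\omega$ is a Cantor set of zero measure and is purely singular continuous. The moments of $x_1$ satisfy \eqref{anom} for every $\psi=\Pi_\omega\phi\ne0$ with $\phi$ finitely supported.
\end{theorem}

\noindent\textit{Remarks.} (i) Neither hypothesis in Theorem~\ref{main} can be omitted. Attaching two identical pendant vertices to each site creates eigenvalues, and the free Laplacian has $I=0$ and is ballistic.\\[1mm]
(ii) Smallness in operator norm would not be enough in Theorem~\ref{stable}. Adding a small positive multiple of $(\theta+n\alpha)\bmod1$ to the potential in \eqref{fib} leads to the class of monotone potentials for which Jitomirskaya and Kachkovskiy prove localization \cite{JK}.\\[1mm]
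(iii) We make no attempt to optimize $a$ and $b$. The proofs do not use hyperbolicity of the trace map.

\medskip

Two steps carry the argument. The first is a rigidity property of $\Omega$: a H\"older cocycle with slow growth is conjugate to a cocycle that depends on $\omega_0$ alone (Lemma~\ref{rigid}). This restores the trace map. The second is a strict form of Minkowski's determinant inequality, which turns $I\ne0$ into sub-ballistic transport (Lemma~\ref{super}).

Several tools come from earlier work. Lemma~\ref{rigid} is built from holonomies, as in \cite{BGV}. Isolating slow solutions by inverses on weighted spaces is familiar from lattice differential equations \cite{MP}, and two-dimensional centers have been used for long-range operators with analytic quasiperiodic potentials in \cite{GJY}. Our scaling estimate is condition~(b) of \cite{DT1}, and we prove it by the Gordon-type method of \cite{DKL}. The quantity in Lemma~\ref{super} is a version of the Hilbert-Schmidt norm that sets the length scale in \cite{JL,KKL}.

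We do not treat energies with several open channels, such as higher energies on a strip, or perturbations with power-law decay. The corresponding questions for non-separable quasicrystals in two dimensions also remain open.

Section~\ref{secred} reduces the eigenvalue equation to two matrices. Theorem~\ref{main} is proved in Sections~\ref{seclow} and \ref{secup}. Theorems~\ref{stable} and \ref{tails} are proved in Section~\ref{secchain}, Theorem~\ref{strip} in Section~\ref{secstrip}, and Theorem~\ref{inter} in Section~\ref{secint}. The appendix contains the proof of a combinatorial lemma.

\section{Reduction to Two Matrices}\label{secred}

We use the following standard facts; see \cite{D}. The subshift $\Omega$ is minimal and uniquely ergodic. It has exactly $n+1$ words of length $n$, each containing $n\alpha+O(1)$ ones. It is linearly repetitive: for some $C$, every word of length $n$ occurs in every word of length at least $Cn$.

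We begin with a well-known limit operator argument; compare \cite{RRS}.

\begin{lemma}\label{bounded}
Let $K\in\cA_\kappa$. If $\inf\{\|K_\omega v\|:\omega\in\Omega,\ \|v\|=1\}=0$, then for some $\omega$ the equation $K_\omega u=0$ has a bounded solution $u\ne0$.
\end{lemma}

\begin{proof}
Given $N$, choose $\omega$ and $v\ne0$ with $\|K_\omega v\|\le\|v\|/N$. The functions $\chi_m(n)=(1-|n-m|/N)_+$ obey $\sum_m\chi_m(n)^2\asymp N$ and $\sum_m|\chi_m(n)-\chi_m(n+j)|^2\lesssim j^2/N$. Hence
$$
\sum_m\|K_\omega\chi_mv\|^2\lesssim N^{-1}\|v\|^2\lesssim N^{-2}\sum_m\|\chi_mv\|^2.
$$
Thus some $v'=\chi_mv\ne0$ satisfies $\|K_\omega v'\|\lesssim N^{-1}\|v'\|\lesssim N^{-1/2}\|v'\|_\infty$. Shift and normalize so that $|v'(0)|=\|v'\|_\infty=1$, and let $N\to\infty$ along a subsequence on which $\omega$ and $v'$ converge pointwise.
\end{proof}

For $M:\Omega\to\SL(2,\C)$, we write $M_n(\omega)=M(S^{n-1}\omega)\cdots M(\omega)$ and $M_{-n}(\omega)=M_n(S^{-n}\omega)^{-1}$ for $n\ge0$.

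\begin{lemma}\label{rigid}
Let $M:\Omega\to\SL(2,\C)$ be H\"older with rate $\nu$, and suppose that $|M_n(\omega)|\lesssim e^{\gamma|n|}$ uniformly, where $2\gamma<\nu$. Then there are $A_0,A_1\in\SL(2,\C)$ and a map $B:\Omega\to\SL(2,\C)$, H\"older with rate $\nu$, such that
$$
B(S\omega)^{-1}M(\omega)B(\omega)=A_{\omega_0}.
$$
If $M$ is real, so are $B,A_0,A_1$. If $M$ depends analytically on a parameter and the hypotheses hold uniformly, then $B,A_0,A_1$ are analytic and obey uniform bounds.
\end{lemma}

\begin{proof}
The parameter $\theta$ orders $\Omega$ as the interval $[0,1]$ in which each point $-n\alpha\bmod1$, $n\ne0$, has been doubled. The least element is $\xi^+$ and the greatest is $\xi^-$. For $n\ne0$, we call the pair of adjacent points $\omega^-=S^{-n}\xi^-<\omega^+=S^{-n}\xi^+$ the $n$-th gap. These two sequences differ only at the sites $n-1$ and $n$. The gaps with $-N\le n\le N+1$ cut $\Omega$ into $2N+2$ intervals, which are the cylinder sets determined by the sites in $[-N,N]$.

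For the $n$-th gap, define
$$
h_n=\lim_jM_j(\omega^+)^{-1}M_j(\omega^-),
$$
where $j\to+\infty$ if $n\le-1$ and $j\to-\infty$ if $n\ge1$. Consecutive terms differ by $O(e^{2\gamma|j|-\nu(|j|+|n|)})$. Hence the limit exists and $|h_n-1|\lesssim e^{-\nu|n|}$. For $n\ne0,1$, the shift maps the $n$-th gap to the $(n-1)$-th, and both limits are taken in the same direction. Therefore
\begin{equation}\label{equiv}
h_{n-1}M(\omega^-)=M(\omega^+)h_n,\qquad n\ne0,1.
\end{equation}

Let $B(\omega)$ be the ordered product of the $h_n$ over all gaps below $\omega$, with higher gaps placed on the left. It converges, as a limit of finite subproducts, because $\sum|h_n-1|<\infty$. At the $n$-th gap, $B(\omega^+)=h_nB(\omega^-)$. If $\omega=\omega'$ on $[-N,N]$, all gaps between $\omega$ and $\omega'$ have $|n|>N$. Thus $B$ is H\"older with rate $\nu$, and so is $\tilde M(\omega)=B(S\omega)^{-1}M(\omega)B(\omega)$.

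By \eqref{equiv}, $\tilde M$ has the same value on the two sides of every gap except the one with $n=1$, which separates $\{\omega_0=0\}$ from $\{\omega_0=1\}$. On each of these two intervals, the oscillation of $\tilde M$ is therefore at most the sum of its oscillations on the cylinders. This sum is $O(Ne^{-\nu N})$ for every $N$, so $\tilde M$ is constant there. The remaining assertions hold because all limits are uniform.
\end{proof}

We apply this to the eigenvalue equation. Let $E_0$ be a one-channel energy of $H^0$, put $K^0=H^0-E_0$, and fix $\sigma=\sigma_0/4$. Let $\cH$ be the space of sequences $u:\Z\to\C^d$ with
$$
\|u\|_*=\sup_ne^{-\sigma|n|}|u(n)|<\infty.
$$
Let $\chi$ be the characteristic function of $[0,\infty)$. For $K\in\cA_\kappa$ with $K^\top=K$, not necessarily real, define
$$
\cS_\omega(K)=\{u\in\cH:K_\omega u=0\},\qquad
W_\omega(u,v)=\sum_nu(n)^\top([K_\omega,\chi]v)(n).
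$$
The matrix elements of $[K_\omega,\chi]$ are $O(e^{-\kappa(|n|+|m|)})$. Hence the Wronskian $W_\omega$ is a bounded antisymmetric bilinear form on $\cH$. It is unchanged if a scalar is added to $K$. On $\cS_\omega(K)$, it is also unchanged if the jump of $\chi$ is moved.

Given matrices $A_0,A_1$ and a word $w=w_1\ldots w_n$, we write $A(w)=A_{w_n}\cdots A_{w_1}$.

\begin{prop}\label{normal}
There is a ball $\cU$ about $K^0$ in $\{K\in\cA_\kappa:K^\top=K\}$ such that the following hold, uniformly in $K\in\cU$ and $\omega\in\Omega$.
\begin{itemize}
\item[{\rm(i)}] There is a kernel $G^+$ with $K_\omega G^+=1$, $|G^+(n,m)|\lesssim e^{-\sigma(n-m)}$, and $G^+\ne(G^+)^\top$.
\item[{\rm(ii)}] There are matrices $A_0(K),A_1(K)\in\SL(2,\C)$ and linear isomorphisms $\Phi_\omega(K):\C^2\to\cS_\omega(K)$ such that
$$
S\Phi_\omega=\Phi_{S\omega}A_{\omega_0},\qquad
\|\Phi_\omega U\|_*\asymp|U|,\qquad
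W_\omega(\Phi_\omega U,\Phi_\omega U')=\det(U,U').
$$
\item[{\rm(iii)}] The map $\omega\mapsto\Phi_\omega$ is H\"older with rate $\sigma/2$, and $|A(w)|\lesssim e^{\sigma|w|/8}$ for all words $w$ occurring in $\Omega$. The maps $\Phi_\omega,A_0,A_1$ are analytic and Lipschitz in $K$, and real for real $K$.
\end{itemize}
\end{prop}

\begin{proof}
We shrink $\cU$ whenever necessary.

\textit{Step 1: Weighted inverses.} Let $\sigma/2\le|t|\le3\sigma/2$. A nonzero bounded solution of $e^{tX}K^0_\omega e^{-tX}v=0$ would give a slow solution $e^{-tX}v$ that decays exponentially at one end, contrary to (C2). By Lemma~\ref{bounded}, the operator $e^{tX}K^0_\omega e^{-tX}$ is bounded below in $\ell^2$, uniformly in $\omega$. Its adjoint is obtained by replacing $t$ with $-t$, so it is invertible.

By compactness in $t$ and perturbation in $K$, the operators $e^{\zeta X}K_\omega e^{-\zeta X}$ have uniformly bounded inverses $R_\zeta$ for $K\in\cU$ and $\sigma/2\le\Re\zeta\le3\sigma/2$. The kernel $G^+(n,m)=e^{-\zeta(n-m)}R_\zeta(n,m)$ is analytic in $\zeta$ and independent of $\Im\zeta$. It is therefore independent of $\zeta$, and
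\begin{equation}\label{gbound}
|G^+(n,m)|\lesssim e^{-\sigma(n-m)-\sigma|n-m|/2}.
\end{equation}
Put $G^-=(G^+)^\top$. Then $G^\pm$ is the inverse of $K_\omega$ on the space $\cH^\pm\subset\cH$ with norm $\sup e^{\pm\sigma n}|u(n)|$. In particular, it is analytic in $K$.

\textit{Step 2: A projection onto the solutions.} Let
$$
\mathcal P_\omega=(G^--G^+)[K_\omega,\chi].
$$
This is a bounded operator from $\cH$ into $\cS_\omega(K)$. If $u\in\cS_\omega(K)$, then
$$
[K_\omega,\chi]u=K_\omega\chi u=-K_\omega(1-\chi)u,\qquad \chi u\in\cH^-,\quad(1-\chi)u\in\cH^+.
$$
Hence $\mathcal P_\omega u=u$, and $\mathcal P_\omega$ is a projection onto $\cS_\omega(K)$. Its rank is two at $K^0$ by (C1) and (C2), and thus throughout $\cU$. This proves (i).

We claim that $\mathcal P_\omega$ is H\"older with rate $\sigma/2$. If $\omega=\omega'$ on $[-N,N]$, then
\begin{equation}\label{kdiff}
|K_\omega(n,m)-K_{\omega'}(n,m)|\lesssim e^{-\kappa|n-m|}\,e^{-\sigma(N-|n|)/2}.
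\end{equation}
For $\|u\|_*\le1$, the sequence $y=[K_\omega,\chi]u$ is $O(e^{-3\sigma|n|})$, and it changes by $O(e^{-\sigma N/2}e^{-3\sigma|n|})$ when $\omega$ is replaced by $\omega'$. By \eqref{gbound}, we have $(G_\omega^\pm y)(n)=O(e^{\mp\sigma n-\sigma|n|/2})$. So by \eqref{kdiff}, $(K_\omega-K_{\omega'})G_\omega^\pm y$ has norm $O(e^{-\sigma N/2})$ in $\cH^\pm$. The resolvent identity now proves the claim.

\textit{Step 3: A cocycle.} For $\omega^*\in\Omega$, choose a real basis of $\cS_{\omega^*}(K^0)$. Its image under $\mathcal P_\omega$ is a basis of $\cS_\omega(K)$, with uniform bounds, for $\omega$ in a cylinder about $\omega^*$ and $K$ near $K^0$. A finite partition of $\Omega$ into cylinders thus yields isomorphisms $\Phi'_\omega:\C^2\to\cS_\omega(K)$ with $\|\Phi'_\omega U\|_*\asymp|U|$. They are H\"older with rate $\sigma/2$, analytic in $K$, and real for real $K$.

The form $W_\omega$ is nondegenerate on $\cS_\omega(K)$. Indeed, the kernel $G^--G^+$ is antisymmetric, so its transposed rows belong to $\cS_\omega(K)$. If $v\in\cS_\omega(K)$ has zero Wronskian with all of them, then $v=\mathcal P_\omega v=0$. After dividing the first basis vector by the Wronskian of the two, we may assume that $W_\omega(\Phi'_\omega U,\Phi'_\omega U')=\det(U,U')$. The relation $S\Phi'_\omega=\Phi'_{S\omega}M(\omega)$ then defines a map $M:\Omega\to\SL(2,\C)$ that is H\"older with rate $\sigma/2$.

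\textit{Step 4: Slow growth.} At $K^0$, (C2) shows that for each $\omega$ there is $n\ge1$ with $|M_n(\omega)|<e^{\sigma n/8}$. By compactness, $n$ can be chosen bounded, and the statement then persists for $K\in\cU$. Splitting an orbit into such segments gives $|M_n(\omega)|\lesssim e^{\sigma|n|/8}$ uniformly. Apply Lemma~\ref{rigid} and set $\Phi_\omega=\Phi'_\omega B(\omega)$. The Lipschitz bounds follow from Cauchy's estimates.
\end{proof}

For $u\in\cS_\omega(K)$, we define its \textit{coordinates} $U(n)\in\C^2$ by $S^nu=\Phi_{S^n\omega}U(n)$. They satisfy
\begin{equation}\label{rec}
U(n+1)=A_{\omega_n}U(n).
\end{equation}
Moreover, there is a fixed integer $R$ such that
\begin{equation}\label{comp}
|u(n)|\lesssim|U(n)|\lesssim\max_{|j|\le R}|u(n+j)|.
\end{equation}
Indeed, $|U(n)|\asymp\sup_je^{-\sigma|j|}|u(n+j)|$, and terms with large $|j|$ can be dropped because $|u(n+j)|\lesssim|U(n+j)|\lesssim e^{\sigma|j|/8}|U(n)|$.

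Let $s_0=0$, $s_1=1$, and $s_{k+1}=s_ks_{k-1}$ be the standard Fibonacci words, and put
$$
F_k=|s_k|,\qquad x_k=\tfrac12\tr A(s_k).
$$
The usual trace identities in $\SL(2,\C)$ give $x_{k+1}=2x_kx_{k-1}-x_{k-2}$. They also show that
\begin{equation}\label{fricke}
I(K)=x_{k+1}^2+x_k^2+x_{k-1}^2-2x_{k+1}x_kx_{k-1}-1
\end{equation}
is independent of $k$, and that the group commutator of $A(s_k)$ and $A(s_{k-1})$ has trace $2+4I(K)$.

This agrees with \eqref{inv} at $K^0$. By (iii), solutions for $\xi^+$ and $\xi^-$ whose coordinates coincide for $n\ge1$ differ by an exponentially small amount at $+\infty$, and similarly at $-\infty$. Thus $\Gamma_\pm$ exist, and they are unique by (C2). In terms of $U(-1)$, we have $\Gamma_-=1$ and $\Gamma_+=(A_0A_1)^{-1}A_1A_0$. Hence $I(E_0)=I(K^0)$.

\section{Proof of Theorem~\ref{main}: The Spectrum and Lower Bounds}\label{seclow}

Choose $J$, $\e$, and $\eta_0>0$ so that $H-E-i\eta\in\cU$ whenever $\|H-H^0\|_\kappa<\e$, $E\in J$, and $0\le\eta\le\eta_0$. We fix $H$ and write $x_k(z)$, $\Phi_\omega(z)$, and so on for the objects belonging to $K=H-z$. The curve in part~(a) is
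$$
\mathbf x(E)=(x_2(E),x_1(E),x_0(E)).
$$
All constants in this section and the next are uniform in $H$, $\omega$, and $E\in J$.

The following lemma is proved in the appendix.

\begin{lemma}\label{squares}
Let $\omega\in\Omega$ and $k\ge3$.
\begin{itemize}
\item[{\rm(i)}] For some $j\in\{k,\ldots,k+3\}$, we have $\omega_{n+F_j}=\omega_n$ for $0\le n<F_j+F_{k-2}$.
\item[{\rm(ii)}] For some $j\in\{k,k+1\}$ and $n_0\in\{0,1\}$, we have $\omega_{n+F_j}=\omega_n$ for $n_0-F_j\le n<n_0$.
\item[{\rm(iii)}] If $|w|=F_k$ and $ww$ occurs in $\omega$, then $w$ is a cyclic permutation of $s_k$.
\end{itemize}
\end{lemma}

If a square of period $F_j$ occupies the sites $[n-F_j,n+F_j)$, then (iii) and the Cayley-Hamilton theorem show that solutions of \eqref{rec} obey
\begin{equation}\label{ch}
U(n+F_j)+U(n-F_j)=2x_jU(n).
\end{equation}
This gives the scaling estimate. We write $\|U\|_N^2=\sum_{0\le n<N}|U(n)|^2$.

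\begin{lemma}\label{scaling}
Let $k\ge3$, and suppose that $|x_j|\le C_0$ for $k\le j\le k+3$. Then every solution of \eqref{rec} satisfies
$$
\|U\|^2_{F_{k+5}}\ge\left(1+\frac1{1+4C_0^2}\right)\|U\|^2_{F_{k-2}}.
$$
\end{lemma}

\begin{proof}
Take $j$ from Lemma~\ref{squares}(i). For $0\le n<F_{k-2}$, \eqref{ch} gives
$$
|U(n)|^2\le(1+4C_0^2)\left(|U(n+F_j)|^2+|U(n+2F_j)|^2\right).
$$
Sum over $n$. The three ranges of indices are disjoint and lie in $[0,F_{k+5})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(a)}]
Let $E\in\Sigma\cap J$. By Lemma~\ref{bounded} and \eqref{comp}, equation \eqref{rec} has a bounded solution $U\ne0$ for some $\omega$. After a shift, both $|U(0)|$ and $|U(1)|$ are $\gtrsim\sup|U|$. Lemma~\ref{squares}(ii) and \eqref{ch} then give $\min(|x_k|,|x_{k+1}|)\le C$ for all $k\ge3$. If $k\ge4$ and $|x_k|>C$, both neighbors of $x_k$ are therefore bounded by $C$, and \eqref{fricke} bounds $x_k$. Thus
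\begin{equation}\label{trbound}
\sup\{|x_k(E)|:k\ge0,\ E\in\Sigma\cap J\}\lesssim1.
\end{equation}

Conversely, suppose that $x_k(E)$ is bounded and $E\notin\Sigma$. For finitely supported $\phi$, the solution $(H_\omega-E)^{-1}\phi-G^+\phi$ lies in $\cS_\omega(H-E)$ and is square summable at $+\infty$. By \eqref{comp} and Lemma~\ref{scaling}, it vanishes. Hence $G^+=(H_\omega-E)^{-1}$ is symmetric, which contradicts Proposition~\ref{normal}(i).
\end{proof}

For the dynamical bounds, let $z=E+i\eta$ with $0<\eta\le\eta_0$, and let $\phi$ be a unit vector supported at $n=0$. We decompose
\begin{equation}\label{dec}
u:=(H_\omega-z)^{-1}\phi=v+G^+\phi,\qquad v\in\cS_\omega(H-z),\quad|(G^+\phi)(n)|\lesssim e^{-\sigma n},
\end{equation}
and denote the coordinates of $v$ by $U(n)$.

\begin{proof}[Proof of Theorem~\ref{main}{\rm(b)}]
Let $E\in\Sigma\cap J$. Since $\mathcal T$ is Lipschitz on bounded sets, \eqref{trbound} and induction give $|x_k(z)-x_k(E)|\le C^{k+1}\eta$ as long as the right-hand side is at most one. So $x_k(z)$ is uniformly bounded for $k\le c\log(1/\eta)$. Iterating Lemma~\ref{scaling} and using \eqref{comp} and \eqref{dec}, we find $a\in(0,1)$ such that
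$$
\eta^{-a}|U(0)|^2\lesssim\sum_{n\ge0}|U(n)|^2\lesssim\|u\|^2+1.
$$
Put $m=\langle\phi,u\rangle$. Then $|m|\lesssim|U(0)|+1$ and $\eta\|u\|^2=\Im m$. It follows that $|m|^2\lesssim1+\eta^{a-1}|m|$, and hence $|m|\lesssim\eta^{a-1}$. The spectral measure of $\phi$ therefore satisfies
$$
\mu_\phi([E-\eta,E+\eta])\le2\eta\Im m\lesssim\eta^a.
$$
Equivalently, $\|\chi_{J'}(H_\omega)\phi\|\lesssim|J'|^{a/2}$ for all intervals $J'\subset J$. By uniformity in $\omega$ and the triangle inequality, this extends to exponentially decaying $\phi$. So $\mu_\psi$ is uniformly $a$-H\"older continuous.

By \cite{La}, this continuity implies that $T^{-1}\int_0^T|\langle e,e^{-itH_\omega}\psi\rangle|^2\,dt\lesssim T^{-a}$, uniformly over unit vectors $e$. On average over $[0,T]$, at least half of the mass is thus outside $|n|\le cT^a$ if $c$ is small. The bound on the moments follows.
\end{proof}

\section{Proof of Theorem~\ref{main}: Upper Bounds}\label{secup}

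We now assume $I(E_0)\ne0$ and shrink $J$ and $\e$ so that $|I(H-E)|\gtrsim1$. Fix a real $E\in J$. For a word $w$ of length $N$, let $T_n=A(w_1\ldots w_n)$ at energy $E$, with $T_0=1$, and define
$$
Q(w)=\sum_{n=0}^{N-1}T_n^\top T_n,\qquad q(w)=\sqrt{\det Q(w)}.
$$
We have $Q(ww')=Q(w)+A(w)^\top Q(w')A(w)$. By Minkowski's inequality, $\sqrt{\det}$ is superadditive on positive $2\times2$ matrices. Hence $q(ww')\ge q(w)+q(w')$. A nonzero invariant forces a definite gain at every scale.

\begin{lemma}\label{super}
There is $b\in(0,1)$ such that $q(w)\gtrsim|w|^{1/b}$ for all words occurring in $\Omega$.
\end{lemma}

\begin{proof}
Write $q_k=q(s_k)$ and $Q=Q(s_k)$. In
$$
s_{k+3}=s_k\,s_{k-1}\,s_k\,s_k\,s_{k-1},
$$
the three copies of $s_k$ are preceded by the empty word, by $s_{k+1}$, and by $s_{k+2}$. Put $B_i=Q^{1/2}A(s_{k+i})Q^{-1/2}\in\SL(2,\R)$ and $P_i=B_i^\top B_i$ for $i=1,2$. Then
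$$
q_{k+3}\ge q_k\sqrt{\det(1+P_1+P_2)}+2q_{k-1},
$$
and
$$
\det(1+P_1+P_2)=3+\tr P_1+\tr P_2+\tr(P_1^{-1}P_2).
$$
Each of the three traces is at least $2$. If $\tr P_1$ and $\tr P_2$ are both close to $2$, then $B_1$ and $B_2$ are close to rotations, and their commutator is close to the identity. But its trace is $2+4I(H-E)$. Hence there is a fixed $\delta>0$ such that
$$
q_{k+3}\ge(3+\delta)q_k+2q_{k-1},\qquad k\ge1.
$$
By induction, $q_k\gtrsim\rho^k$, where $\rho$ is the positive root of $\rho^4=(3+\delta)\rho+2$. For $\delta=0$ this root is $1/\alpha$, so $\rho=\alpha^{-1/b}$ with $b<1$. Finally, $F_k\asymp\alpha^{-k}$, and every word $w$ contains some $s_k$ with $F_k\gtrsim|w|$.
\end{proof}

The lemma improves the exponent in the Combes-Thomas estimate from $\eta$ to $\eta^b$.

\begin{prop}\label{ct}
For $E\in J$ and $0<|\eta|\le\eta_0$,
$$
|(H_\omega-E-i\eta)^{-1}(n,m)|\lesssim|\eta|^{-1}\exp\left(-c|\eta|^b|n-m|\right).
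$$
\end{prop}

\begin{proof}
We may assume $0<\eta<1$, and we use the notation of \eqref{dec}. By symmetry and uniformity in $\omega$, it suffices to prove that
\begin{equation}\label{tail}
Z(m):=\sum_{n\ge m}|u(n)|^2\lesssim\eta^{-2}e^{-c\eta^bm},\qquad m\ge0.
\end{equation}

For $m\ge1$, the equation $(H_\omega-z)u=\phi$ gives the current identity
$$
2\eta Z(m)=\left|W_{S^m\omega}\big(\overline{S^mu},S^mu\big)\right|.
$$
By \eqref{dec} and the Lipschitz dependence of $\Phi$ on $z$, we have in $\cH$
$$
S^mu=\Phi_{S^m\omega}(E)U(m)+O\left(\eta|U(m)|+e^{-\sigma m}\right).
$$
Since $\Phi_{S^m\omega}(E)$ is real, Proposition~\ref{normal}(ii) yields
\begin{equation}\label{flux}
\eta Z(m)\lesssim|\det(\Re U(m),\Im U(m))|+\eta|U(m)|^2+\eta^{-1}e^{-2\sigma m}.
\end{equation}

To estimate the determinant, let $w=\omega_m\ldots\omega_{m+N-1}$, where $N$ is minimal with $\eta q(w)\ge1$. By Lemma~\ref{super}, $N\le\ell:=\lceil C\eta^{-b}\rceil$. The last term in $Q(w)$ is bounded by a constant times the preceding one, so minimality also gives $\eta q(w)\lesssim1$. Variation of constants in \eqref{rec} gives, for $0\le n<N$,
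$$
U(m+n)=T_nU(m)+\sum_{j=1}^nT_nT_j^{-1}D_j\,U(m+j-1),\qquad|D_j|\lesssim\eta.
$$
Because $\det T_j=1$ and the adjugate is linear on $2\times2$ matrices,
$$
\sum_{0\le n,j<N}\|T_nT_j^{-1}\|_{\mathrm{HS}}^2=\tr\big(Q(w)\adj Q(w)\big)=2q(w)^2\lesssim\eta^{-2}.
$$
The Cauchy-Schwarz inequality now shows that
$$
\langle U(m),Q(w)U(m)\rangle=\sum_{n=0}^{N-1}|T_nU(m)|^2\lesssim\sum_{n=0}^{N-1}|U(m+n)|^2.
$$
For every $U\in\C^2$, we have $2q(w)|\det(\Re U,\Im U)|\le\langle U,Q(w)U\rangle$, as one sees by applying $Q(w)^{1/2}$ to both columns. Inserting these bounds into \eqref{flux}, we get
$$
Z(m)\lesssim\sum_{n=0}^{\ell-1}|U(m+n)|^2+\eta^{-2}e^{-2\sigma m}.
$$

Put $L=\ell+2R$. We apply the last bound at $m+R$ and use \eqref{comp} and \eqref{dec}. For $m\ge0$, this gives
$$
Z(m+L)\le Z(m+R)\le C\big(Z(m)-Z(m+L)\big)+C\eta^{-2}e^{-2\sigma m}.
$$
Thus $Z(m+L)\le\frac C{C+1}Z(m)+\eta^{-2}e^{-2\sigma m}$. Since $Z(0)\le\eta^{-2}$ and $L\lesssim\eta^{-b}$, iteration gives \eqref{tail}.
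\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(c)}]
Let $\tilde f$ be an almost analytic extension of $f$, supported over $J$, so that $\bar\partial\tilde f(E+i\eta)=O(|\eta|^k)$ for every $k$. Let $\vartheta\in C_c^\infty(-2,2)$ be equal to one on $[-1,1]$. The Helffer-Sj\"ostrand formula \cite{Da} reads
$$
e^{-itH_\omega}f(H_\omega)=\frac1\pi\iint e^{-itz}\,\bar\partial\big[\tilde f(z)\vartheta(t\eta)\big]\,(H_\omega-z)^{-1}\,dE\,d\eta.
$$
The scalar factor vanishes for $|\eta|>2/t$. It is $O(|\eta|^k)$ for $|\eta|\le1/t$ and $O(t)$ in between. For large $t$, Proposition~\ref{ct} therefore gives
$$
|(e^{-itH_\omega}f(H_\omega))(n,m)|\lesssim(1+|n-m|)^{-k}+t\exp\left(-ct^{-b}|n-m|\right)
$$
for every $k$. Use this for $|n-m|\ge C_pt^b\log t$, and use the bound $\|f\|_\infty$ on the operator norm for the remaining $n$. This bounds the $p$-th moment by a constant times $|m|^p+(t^b\log t)^p$ when $\phi$ is a unit vector supported at $m$. The triangle inequality gives the assertion for exponentially decaying $\phi$.

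It remains to estimate the dimension. Let $E\in\Sigma\cap J$, let $\eta>0$ be small, and put $L=\lceil\eta^{-b}\log^2\eta\rceil$. Obtain $G$ from $(H_\omega-E-i\eta)^{-1}$ by deleting the matrix elements with $|n-m|>L$. By Proposition~\ref{ct}, the deleted part has norm at most one, so $\|G\|\ge\eta^{-1}-1$. As $G$ has band width $L$, there is a unit vector $\phi$ supported on $L$ consecutive sites with $\|G\phi\|\gtrsim\eta^{-1}$. Then $v=G\phi$ is supported on $3L$ consecutive sites and
$$
\|(H_\omega-E)v\|\lesssim1\lesssim\eta\|v\|.
$$
The restriction of $\omega$ to the $L$-neighborhood of these sites occurs in $\xi^+$ within $[0,CL]$. Moving $v$ to that occurrence adds an error $O(e^{-\kappa L})\|v\|$. So $E$ lies within $C\eta$ of an eigenvalue of the restriction of $H_{\xi^+}$ to $[0,CL]$. Hence $\Sigma\cap J$ is covered by $O(\eta^{-b}\log^2\eta)$ intervals of length $\eta$.
\end{proof}

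\section{Application to Chains}\label{secchain}

\begin{proof}[Proof of Theorem~\ref{tails}]
Let $E\in\Sigma$. In this proof, $M_n(\omega)$ denotes the usual transfer matrix, $\gamma$ its Lyapunov exponent, and $U(n)=(u(n),u(n-1))^\top$. By unique ergodicity \cite{F}, for every $\delta>0$,
\begin{equation}\label{furman}
|M_n(\omega)|\le C_\delta e^{(\gamma+\delta)|n|}\qquad\text{for all }\omega,n.
\end{equation}
Since $\det M_n=1$, conditions (C1) and (C2) will follow if $\gamma=0$.

Suppose that $\gamma>0$. By Lemma~\ref{bounded}, there are $\omega$ and a solution $u$ with $|U(0)|\ge1$ and $\sup|U|\le2$. For each $N$, there is $\omega'$ with $|M_{2N}(\omega')|\ge e^{2\gamma N}$. Since $v$ is H\"older, half of this lower bound remains valid for all sequences that agree with $\omega'$ on $[-CN,CN]$, if $C$ is large. By linear repetitivity, there are sites $m_-\le-N$ and $m_+\ge N$ with $|m_\pm|\lesssim N$ such that the transfer matrix of $\omega$ from $m_\pm-N$ to $m_\pm+N$ has norm at least $e^{2\gamma N}/2$.

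Let $m$ be one of these sites, and split that matrix at $m$ as $M''M'$. We may take $u$ real. Let $e=U(m)/|U(m)|$, and let $e'$ be a unit vector orthogonal to $e$. Then $|M''e|\le2/|U(m)|$ and $|(M')^\top e'|=|(M')^{-1}e|\le2/|U(m)|$. Inserting $1=ee^\top+e'(e')^\top$ between the two factors gives
$$
\tfrac12e^{2\gamma N}\le\frac{2(|M'|+|M''|)}{|U(m)|}.
$$
By \eqref{furman}, $|U(m_\pm)|\lesssim e^{-\gamma N/2}$.

For large $N$, the restriction $\psi$ of $u$ to $[m_-,m_+)$ therefore satisfies $\|(H_\omega-E)\psi\|\le e^{-cN}\|\psi\|$. With a smaller $c>0$, the same holds for its translate to any occurrence of the word $\omega|_{[m_--N,m_++N]}$. We can select such occurrences with density $\gtrsim1/N$ and without overlaps. By the min-max principle, the density of states measure $\mathcal N$ obeys
$$
\mathcal N([E-e^{-cN},E+e^{-cN}])\gtrsim1/N
$$
for all large $N$. As $\sum1/N$ diverges, $\int\log|E-x|\,d\mathcal N(x)=-\infty$. This contradicts the Thouless formula, according to which this integral equals $\gamma$ at every energy \cite{CS}.

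The remaining assertions follow from Theorem~\ref{main}(b) and its proof. Indeed, finitely many of the intervals $J$ cover $\Sigma$, so the whole spectral measure of $\psi$ is uniformly H\"older continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
Every point of the spectrum of $H_\lambda$ is a one-channel energy by Theorem~\ref{tails}. The commutator of the two one-step transfer matrices has trace $2+\lambda^2$, so $I=\lambda^2/4\ne0$. Cover this spectrum by finitely many intervals from Theorem~\ref{main}. If $\e$ is small, they also cover $\Sigma$, and Theorem~\ref{main} applies to $H$ on each of them. Take the least of the exponents $a$ and the greatest of the exponents $b$.

A partition of unity shows that $\mu_\psi$ is uniformly $a$-H\"older continuous and that $|X|_\psi^p(t)\lesssim(t^b\log t)^p$. This gives \eqref{anom}, absence of eigenvalues, and $\dim_H\Sigma\ge a$. Since $\overline{\dim}_B\,\Sigma\le b<1$, the spectrum has zero measure and supports no absolutely continuous component. It has no isolated points because there are no eigenvalues.
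\end{proof}

\section{Application to Strips}\label{secstrip}

\begin{proof}[Proof of Theorem~\ref{strip}]
\textit{Step 1: Lyapunov exponents.} Let $T(w)$ be the $2d\times2d$ symplectic transfer matrix of a word $w$. On a linearly repetitive subshift, $\Theta(w)/|w|$ converges as $|w|\to\infty$ for every subadditive function $\Theta$ on words \cite{Le}. Apply this to the logarithms of the norms of the exterior powers of $T(w)$. It follows that all singular values grow uniformly at the rates given by the Lyapunov exponents. A uniform exponential gap between singular values implies a dominated splitting \cite{BG}. So there is a continuous invariant splitting with one summand for each distinct exponent, on which vectors grow at exactly that rate.

If $\sigma_0$ is less than the modulus of every nonzero exponent, the slow solutions are those in the summand with exponent zero. They satisfy (C2), and their dimension is even and independent of $\omega$. This proves the first assertion.

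\textit{Step 2: Bounded solutions at $E_0$.} Put $K=H_\omega-E_0\ge0$, and write $x,y$ for vertices of the strip. Let $u$ be a bounded real solution, and let $\chi_N(n)=(1-|n|/N)_+$. The off-diagonal elements of $K$ are nonpositive, so
$$
\langle\chi_N|u|,K\chi_N|u|\rangle\le\langle\chi_Nu,K\chi_Nu\rangle=\sum_{\text{edges }xy}(\chi_N(x)-\chi_N(y))^2u(x)u(y)=O(1/N).
$$
Hence $\|K\chi_N|u|\|\to0$, and $|u|$ is a solution. A nonnegative solution $\psi$ obeys the Harnack inequality $\psi(y)\le C\psi(x)$ for neighbors $x,y$, so it is either zero or positive everywhere. Applying this to $|u|\pm u$, we see that a nonzero $u$ has a strict sign. Thus the bounded solutions form a space of dimension at most one, spanned by a positive function.

\textit{Step 3: $E_0$ is a one-channel energy.} By Lemma~\ref{bounded} and Step~2, there is a positive bounded solution $\psi$ for some $\omega$. The space of slow solutions therefore has dimension at least two. If its dimension is larger, there is a real slow solution $u$, not proportional to $\psi$, with $W_\omega(\psi,u)=0$. The function $h=u/\psi$ satisfies
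$$
\sum_{y\sim x}c_{xy}(h(y)-h(x))=0,\qquad c_{xy}=\psi(x)\psi(y).
$$
The vanishing of the Wronskian says that the flux $\sum c_{xy}(h(y)-h(x))$ between any two consecutive layers $\{n\}\times\mathsf G$ and $\{n+1\}\times\mathsf G$ is zero.

Let $\mathcal E(N)$ be the sum of $c_{xy}(h(x)-h(y))^2$ over the edges within $[-N,N]\times\mathsf G$. Summation by parts gives
$$
\mathcal E(N)=\sum c_{xy}\,h(x)\,(h(y)-h(x)),
$$
where the sum is over the edges with $x$ inside and $y$ outside. At each of the two ends, we may subtract from the factor $h(x)$ the value of $h$ at one vertex of that layer, since the flux is zero. As $\mathsf G$ is connected, the Harnack and Cauchy-Schwarz inequalities then give
$$
\mathcal E(N-1)\le\mathcal E(N)\le C\big(\mathcal E(N+1)-\mathcal E(N-1)\big).
$$
Since $h$ is not constant, $\mathcal E(N)$ grows exponentially. This contradicts (C2), because $c_{xy}(h(x)-h(y))^2\lesssim u(x)^2+u(y)^2$.

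\textit{Step 4: The invariant.} Let $v_1\ge v_0$ and $v_1\not\equiv v_0$, and suppose that $I(E_0)=0$. The commutator of $A_0$ and $A_1$ then has trace $2$, so these matrices have a common eigenvector $e$. A word of length $n$ has $n\alpha+O(1)$ ones. Hence the solution of \eqref{rec} with $U(-1)=e$ obeys $|U(n)|\asymp e^{\gamma n}$ for some $\gamma\in\R$, and $\gamma=0$ by (C2).

Let $\psi^\pm$ be the corresponding bounded solutions for $\xi^\pm$. Their coordinates agree for all $n\ne0$, so $\psi^+-\psi^-$ decays exponentially at both ends. By Step~2, \eqref{comp}, and the Harnack inequality, we can normalize $e$ so that both are positive and $\psi^\pm\asymp1$. Then $h=\psi^+/\psi^-$ tends to $1$ exponentially at both ends.

The reflection $n\mapsto-1-n$ exchanges $\xi^+$ and $\xi^-$. By Step~2, $\psi^+(-1-n,i)$ is a constant multiple of $\psi^-(n,i)$. So $h(-1-n,i)h(n,i)$ is constant, and the limit $n\to\infty$ gives
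\begin{equation}\label{refl}
h(-1-n,i)\,h(n,i)=1.
\end{equation}
With $c_{xy}=\psi^-(x)\psi^-(y)$, the two eigenvalue equations give, for $x=(n,i)$ and $n\ge0$,
\begin{equation}\label{superh}
\sum_{y\sim x}c_{xy}(h(x)-h(y))=\delta_{n,0}\,(v_1(i)-v_0(i))\,\psi^+(x)\psi^-(x)\ge0.
\end{equation}

Suppose that $h\le1$ somewhere in the half-strip $n\ge0$. Then $h$ attains its minimum $m\le1$ over the half-strip. All neighbors of a minimizer have $h\ge m$; for a neighbor in the layer $n=-1$, this follows from \eqref{refl}. By \eqref{superh}, they all have $h=m$, and the right-hand side vanishes at the minimizer. By connectedness, every vertex of the half-strip is a minimizer, and so $v_1\equiv v_0$. This is excluded, and hence $h>1$ for $n\ge0$.

Choose $t$ with $1<t<\min_ih(0,i)$, and let $k=(t-h)_+$ on the half-strip. Multiply \eqref{superh} by $k(x)$ and sum by parts. There is no boundary term, because $k$ vanishes on the layer $n=0$ and the differences of $h$ decay exponentially. We obtain
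$$
0=\sum c_{xy}(k(x)-k(y))(h(x)-h(y))\le-\sum c_{xy}(k(x)-k(y))^2,
$$
with sums over the edges of the half-strip. Thus $k$ is constant. But $k$ vanishes at $n=0$ and tends to $t-1>0$. This contradiction shows that $I(E_0)\ne0$.
\end{proof}

\section{Application to Interacting Particles}\label{secint}

We use degenerate perturbation theory \cite{K} to identify the band of bound states, exactly, with an operator covered by Theorem~\ref{stable}.

\begin{proof}[Proof of Theorem~\ref{inter}]
Write
$$
g^{-1}\mathbf H_\omega-\tbinom r2=\mathbf D+s\mathbf T+\tau\mathbf V,\qquad\mathbf T=\sum_j\Delta_j,\quad\mathbf V=\sum_j\omega_{x_j},
$$
where $s=1/g$ and $\tau=\lambda s^r$. Here $\mathbf D$ is multiplication by a function with nonpositive integer values that vanishes exactly at the points $(n,\ldots,n)$. Let $P:\ell^2(\Z)\to\ell^2(\Z^r)$ be the embedding onto these points. For the moment, treat $s$ and $\tau$ as independent small parameters. Then
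$$
\Pi=\frac1{2\pi i}\oint_{|\zeta|=1/2}(\zeta-\mathbf D-s\mathbf T-\tau\mathbf V)^{-1}\,d\zeta
$$
is close to $PP^*$, so $Y=\Pi P(P^*\Pi P)^{-1/2}$ is an isometry of $\ell^2(\Z)$ onto the range of $\Pi$. The operator $h=Y^*(\mathbf D+s\mathbf T+\tau\mathbf V)Y$ is real and symmetric, and
\begin{equation}\label{heff}
h=(P^*\Pi P)^{-1/2}\left[\frac1{2\pi i}\oint\zeta P^*(\zeta-\mathbf D-s\mathbf T-\tau\mathbf V)^{-1}P\,d\zeta\right](P^*\Pi P)^{-1/2}.
\end{equation}

Expand $Y$ and $h$ in powers of $s$ and $\tau$. A coefficient of total degree $m$ has norm at most $C^{m+1}$. It involves at most $m$ hops, and only letters of $\omega$ within distance $m$ of the starting point. Hence, for small $s$ and $\tau$, the series for $h$ converges in $\cA_1$, and
\begin{equation}\label{ybound}
|Y(x,n)|\lesssim\exp\Big(-\sum_j|x_j-n|\Big).
\end{equation}

The bracket in \eqref{heff} has no constant term, and its linear term is multiplication by $r\tau\omega_n$. The coefficients of the pure powers of $s$ are translation invariant. Moving the cluster by $j$ sites takes at least $r|j|$ hops. So in each factor of \eqref{heff}, these coefficients are scalars in degrees less than $r$.

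In degree $r$, the off-diagonal part of $h$ therefore comes from the bracket, and from the $r!$ orders in which all particles can move by one site. After $l$ such hops, $\mathbf D=-l(r-l)$. The resulting hopping amplitude is
$$
t_r=r!\prod_{l=1}^{r-1}\frac1{l(r-l)}=\frac r{(r-1)!}.
$$
Now set $\tau=\lambda s^r$. For a real scalar $c(s)$, we conclude that
$$
\left\|\frac{h-c(s)}{t_rs^r}-H_{(r-1)!\,\lambda}\right\|_1=O(s),
$$
the norm being that of $\cA_1$. For large $g$, Theorem~\ref{stable} applies to the first operator on the left. An affine change of energy affects neither the spectral type nor the exponents $\beta^\pm$.

Finally, $\Pi\phi=Y(Y^*\phi)$, and $Y^*\phi$ decays exponentially by \eqref{ybound}. The same bound shows that $Y$ and $Y^*$ are bounded between the $\ell^2$ spaces with weights $(1+|n|)^p$ and $(1+|x_1|)^p$. So the moments of $x_1$ have the same growth exponents as those of $n$.
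\end{proof}

\begin{appendix}

\section{Squares in the Fibonacci Subshift}

\begin{proof}[Proof of Lemma~\ref{squares}]
The assertions concern finite words, so we may take $\omega=\omega(\theta)$ with $\theta\notin\Z+\alpha\Z$. For $j\ge1$, put
$$
\delta_j=F_j\alpha-F_{j-1}=(-1)^j\alpha^{j+1}.
$$
Call $m$ a \textit{$j$-defect} if $\theta+m\alpha$ lies, modulo one, strictly between $0$ and $-\delta_j$. By the definition of $\omega(\theta)$, we have $\omega_{n+F_j}=\omega_n$ unless $n$ or $n+1$ is a $j$-defect.

Let $j\ge2$, let $m$ be a $j$-defect, and let $m'$ be a $(j+1)$-defect. We claim that
\begin{equation}\label{sep}
m'-m\ge F_j\qquad\text{or}\qquad m'-m\le-F_{j+1}.
\end{equation}
Indeed, for some integer $p$, the number $(m'-m)\alpha-p$ lies strictly between $0$ and $\delta_j-\delta_{j+1}=\delta_j/\alpha$. There are integers $x,y$ with
$$
(m'-m,p)=x(F_{j-1},F_{j-2})+y(F_j,F_{j-1}).
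$$
Since $\delta_{j-1}=-\delta_j/\alpha$, they satisfy $x/\alpha<y<(x+1)/\alpha$. So either $x\ge0$ and $y\ge1$, or $x\le-1$ and $y\le-1$. This proves \eqref{sep}.

If (i) fails, then for each $j\in\{k,\ldots,k+3\}$ there is a $j$-defect $m_j\in[0,F_j+F_{k-2}]$. As $m_j<F_{j+1}$, \eqref{sep} gives $m_{j+1}\ge m_j+F_j$. Hence
$$
m_{k+3}\ge F_k+F_{k+1}+F_{k+2}=F_{k+3}+F_k,
$$
which is impossible.

If (ii) fails, then for each $n_0\in\{0,1\}$ there are a $k$-defect $m\in[n_0-F_k,n_0]$ and a $(k+1)$-defect $m'\in[n_0-F_{k+1},n_0]$. By \eqref{sep}, one of them equals $n_0$. Thus both $\theta$ and $\theta+\alpha$ are within $\alpha^4$ of an integer. This is impossible, since the distance from $\alpha$ to $\Z$ is $\alpha^2>2\alpha^4$.

For (iii), note that $s_ks_k$ occurs in $\Omega$, and that the numbers of zeros and ones in $s_k$ are coprime. Hence $s_k$ has $F_k$ distinct cyclic permutations, and they all occur. Only one other word of that length occurs. If $ww$ occurs, so do all cyclic permutations of $w$. Were $w$ the exceptional word, they would all equal $w$, and $w$ would be constant. But neither $00$ nor $111$ occurs in $\Omega$.
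\end{proof}

\end{appendix}

\end{document}
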